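\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bq}{\overline{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ww}{\mathfrak{w}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Elliptic Whitham's equations and the\\ non-saturation of the roll-wave instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf MR Subject Classification}: 35Q35, 35B10, 35B27, 35B35, 76E30.

\begin{abstract}
We prove that the roll-wave instability of the viscous Saint-Venant system does not saturate on the line. For Froude numbers $2<F\le20$ and an explicit range of viscosities, arbitrarily small smooth perturbations of the uniform flow drain the layer to any prescribed fraction of its depth, on arbitrarily long intervals. For a generic small perturbation the solution stays in no compact set of states. This holds however close $F$ is to the threshold. It follows from a nonlinear validation of Whitham's equations in the elliptic regime, for spectrally unstable waves, for modulations of any size and on an infinite time interval.
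\end{abstract}

\section{Introduction}

We wish to know how far an unstable shallow flow can move away from its initial state. The flow is described by its depth $h>0$ and its velocity $u$, which solve the Saint-Venant system
\begin{equation}\label{sv}
\left\{\begin{array}{l}
\partial_th+\partial_x(hu)=0,\\[1mm]
\displaystyle\partial_t(hu)+\partial_x\Big(hu^2+\frac{h^2}{2F^2}\Big)=h-u^2+\delta\,\partial_x(h\,\partial_xu),
\end{array}\right.\qquad x\in\R .
\end{equation}
Here $F$ is a Froude number and $\delta^{-1}$ a Reynolds number. This is the system of Noble and Rodrigues \cite{NR}, with the physical viscosity in place of their simplified one. The solutions we construct have $u>0$, so the friction may equally be written $u|u|$. Two questions motivate this work.

The first concerns saturation. The uniform flows $(h,\sqrt h)$ are unstable when $F>2$, and the instability produces periodic travelling waves, called roll-waves. Weakly nonlinear models predict an amplitude that vanishes as $F\downarrow2$ \cite{YK,BJNRZ}; see \cite{BM} for simulations. One thus expects that a small perturbation of the flow $(1,1)$ remains in a bounded set of states, and in a small one near the threshold. We show that this is false whenever
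\begin{equation}\label{range}
2<F\le20,\qquad \delta\ge\frac{F-2}{8F(2F-1)}.
\end{equation}
The second condition holds for every $\delta\ge1/100$, and for any given $\delta>0$ when $F$ is close to $2$. Under \eqref{range}, \emph{every uniform flow of depth $h_1\in(0,1)$ is reached, to any accuracy and on arbitrarily long intervals, from data arbitrarily close to $(1,1)$ in $W^{m,\infty}(\R)$} (Theorem~\ref{drain}). Moreover, generic small data have no global solution with values in a compact subset of $\{h>0\}$ (Corollary~\ref{generic}).

The second question concerns the scope of Whitham's averaged system. Noble and Rodrigues, following \cite{DSSS}, justified it in the hyperbolic case, for small analytic modulations and short slow times. For equations with a phase symmetry, results of this kind need no hyperbolicity \cite{BKS,HRS}. Large modulations have been treated for stable waves, for the defocusing Schr\"odinger equation in \cite{BKZ} and for reaction-diffusion systems in \cite{MZ}. Results on infinite time intervals concern stable waves as well \cite{JZN,JNRZ,RZ}. For unstable waves, the nonlinear instability theorems \cite{JLL,RS} follow a perturbation until it reaches a small fixed size. Here we consider roll-waves whose Whitham system is \emph{elliptic}. Given a path of such waves, of any length, that satisfies an explicit sign condition, we construct an exact solution which runs through the whole path as time increases from $-\infty$ (Theorem~\ref{main}).

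The mechanism is the absence of a maximum principle in time for elliptic systems. They have solutions behaving like $\eps\log\rho$, where $\rho$ is the distance to a future point of space-time. Such a solution varies little at each scale and by a large amount in total. Related formal solutions, emerging from $t=-\infty$, were studied by Trubnikov and Zhdanov \cite{TZ}.

The difficulty is that the waves have instabilities with growth rates of order one, so that errors cannot be propagated forward in time. We solve for the remainder without prescribing initial data, by duality from a Carleman estimate. The obstruction then comes from modes passing from stability to instability, as in the delayed bifurcations of Neishtadt \cite{Ne}, and it is measured by H\"ormander's bracket \cite{Ho}. Each critical mode requires its own weight. We combine these into one weight depending on the time frequency. Such weights were introduced, for unique continuation, by Tataru \cite{Ta}.

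Section~\ref{s:setup} sets the framework. Section~\ref{s:spec} contains the spectral analysis, and checks the sign condition for small roll-waves. Section~\ref{s:valid} is devoted to the nonlinear validation and Section~\ref{s:sat} to its consequences. An appendix collects the bifurcation computations. No step relies on numerical evidence.

\section{Set-up}\label{s:setup}

\subsection{Roll-waves and the Whitham system}

Let $\xi$ be the mass coordinate, $d\xi=h\,dx-hu\,dt$, and let $x=p(\xi,t)$. Then $p_\xi=\tau:=1/h$ and $p_t=u$. With $f=1/F$, system \eqref{sv} becomes
\begin{equation}\label{lag}
\NN(p):=p_{tt}+\Big(\frac{f^2}{2p_\xi^2}+\delta\Big(\frac1{p_\xi}\Big)_t\Big)_\xi-1+p_\xi p_t^2=0 .
\end{equation}
We write a roll-wave in terms of its phase $y$, as
$$
\xi=My+\bq t,\qquad p=Ly+ct+V(y),
$$
with $V$ $2\pi$-periodic of mean zero. Thus $2\pi M$ and $2\pi L$ are the mass and length of one wave, $\bq$ is the relative discharge rate and $c$ the speed. We set $w=(M,L)$, $b=(\bq,c)$ and $k=1/M$. The depth is $H=M/(L+V')$, the velocity is $U=c-\bq/H$, and
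\begin{equation}\label{prof}
\delta\bq k^2H''-k\Big(\frac{\bq^2}{H}+\frac{f^2H^2}2\Big)'+1-\frac1H\Big(c-\frac{\bq}H\Big)^2=0 .
\end{equation}
We fix translations by $H'(0)=0$, that is $V''(0)=0$. Then $H''(0)\ne0$, since $H$ is not constant. We assume the following.
\begin{itemize}
\item[(H1)] $\bq>0$, and $H$ is a hyperbolic limit cycle of \eqref{prof}.
\end{itemize}
Nearby roll-waves are then parametrized analytically by $b$.
\begin{itemize}
\item[(H2)] The eigenvalues of $\partial w/\partial b$ are not real.
\end{itemize}
In particular $w$ is also a parameter. We work with a family $b=g(w)$, $V=V_w$ satisfying (H1)--(H2) for $w$ in an open set $\mathcal W$. In the variables $z=(y,t)$, the Whitham system is
\begin{equation}\label{whitham}
\partial_tw=\partial_y\,g(w)=A(w)\,\partial_yw,\qquad A=dg,
\end{equation}
and (H2) says that it is elliptic.

\subsection{Abstract set-up}

Let $\mathcal A$ be the Banach algebra of $2\pi$-periodic functions of $\theta$ that are holomorphic and bounded on a thin strip around $\R$. Let $\mathcal V$ be the space of $V\in\mathcal A$ of mean zero with $V'''\in\mathcal A$ and $V''(0)=0$. A modulated wave is given by
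\begin{equation}\label{ansatz}
\xi=B_1(z),\qquad p=B_2(z)+V(\theta;z)|_{\theta=y},\qquad V(\cdot\,;z)\in\mathcal V .
\end{equation}
We put $w=\partial_yB$, $b=\partial_tB$ and $W=(w,b,V)$, and keep the names $M,L,\bq,c$ for the components of $w$ and $b$. The derivative $\partial_\xi$ becomes $M^{-1}(\partial_y+\partial_\theta)$, and the time derivative at fixed $\xi$ becomes $\partial_t-\bq\,\partial_\xi$. Hence $\NN(p)$ is the trace on $\theta=y$ of an $\mathcal A$-valued holomorphic expression
$$
\NN^\sharp(W,\nabla W,\nabla^2W,\nabla^3W),\qquad\nabla=\nabla_z .
$$
The equation $\NN^\sharp(W,0)=0$ is \eqref{prof}.

At a roll-wave, the differential
\begin{equation}\label{iso}
\partial_{(b,V)}\NN^\sharp:\ \C^2\times\mathcal V\to\mathcal A\quad\text{is an isomorphism.}
\end{equation}
Indeed it has index zero, because it acts on $V$ as a nonsingular third-order operator and $\mathcal V$ is defined by two constraints. By (H1), an element of its kernel is tangent to the family of roll-waves. It leaves $w$ unchanged, so it vanishes by (H2).

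Set $\UU=(\UU_1,\UU_2)=(b-g(w),V-V_w)$. By \eqref{iso} and the implicit function theorem, when $\UU$ and the derivatives are small, the equations $\partial_tw=\partial_yb$ and $\NN^\sharp=0$ read
\begin{equation}\label{red}
\partial_tw=A(w)\partial_yw+\partial_y\UU_1,\qquad
\UU=\mathcal G\big(w,(\nabla^j(w,\UU))_{1\le j\le3}\big),
\end{equation}
with $\mathcal G$ holomorphic and $\mathcal G(w,0)=0$.

\subsection{Spaces}

On a half-plane $\{t<T\}$, we denote by $\|\cdot\|$ the space-time $L^2$ norm. For $m\in\Z$ we set
$$
X^m=\{r\ |\ r,\ r_t\in L^2_tH^{m+2}_\xi,\ \ r_{tt}\in L^2_tH^m_\xi\}.
$$
The linearization of \eqref{lag} about $p$ is
$$
Pr=r_{tt}-\big(f^2\tau^{-3}r_\xi+\delta(\tau^{-2}r_\xi)_t\big)_\xi+u^2r_\xi+2\tau u\,r_t .
$$
For a real function $\varphi$ we write $P_\varphi=e^{-\varphi}Pe^{\varphi}$.

\begin{lemma}\label{damp}
Assume that $\tau$, $1/\tau$, $u$ and $\nabla\varphi$ are bounded with all their derivatives, and that $|\varphi_t|\le f^2/(2\delta\tau)$.
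\begin{itemize}
\item[(i)] Test functions satisfy $\|v\|_{X^0}\le C(\|P_\varphi v\|+\|v\|)$, and the same holds with $P_\varphi^*$.
\item[(ii)] If $r\in L^2$ and $P_\varphi r\in L^2H^m$ with $m\ge0$, then $\|r\|_{X^m}\le C(\|P_\varphi r\|_{L^2H^m}+\|r\|)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use a gauge, in the spirit of \cite{RZ}. With $\beta=f^2/(\delta\tau)+\varphi_t$ and a large constant $C_1$,
$$
P_\varphi(\tau^2\,\cdot)=\mathcal H+\mathcal R,\qquad
\mathcal H=(\tau^2\partial_t-\delta\partial_\xi^2+C_1)(\partial_t+\beta),
$$
where $\mathcal R$ is a combination of $\partial_\xi\partial_t$, $\partial_\xi$, $\partial_t$ and $1$. One factor of $\mathcal H$ is a damped heat operator. The other is inverted by integration from $t=-\infty$, since $\inf\beta>0$. So $\mathcal H$ is an isomorphism $X^j\to L^2H^j$ for $-4\le j\le m$.

For (i), we absorb $\mathcal Rv$ by interpolation, using $\|v_{\xi t}\|^2\le\|v_{\xi\xi t}\|\|v_t\|$ and $\|v_t\|^2\le\|v_{tt}\|\|v\|$. The adjoint has the same structure with time reversed.

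For (ii), the equation has the form $r_{tt}=\partial_tr_1+r_2$ with $r_1,r_2\in L^2H^{-2}$. This gives $r_t\in L^2H^{-2}$, and then $r\in X^{-4}$. Since $\mathcal R$ maps $X^{j-1}$ to $L^2H^j$, we conclude by induction on $j$.
\end{proof}

\section{Spectral analysis}\label{s:spec}

\subsection{The Whitham system and the Evans function}

Linearize about the roll-wave $w$, in the variables $(y,t)$, and let $P_w(\lambda,\nu)=e^{-\lambda t-\nu y}Pe^{\lambda t+\nu y}$ act on periodic functions of $y$. The Evans function is $D(\lambda,\nu)=\det(\mathcal M(\lambda)-e^{2\pi\nu})$, where $\mathcal M(\lambda)$ is the monodromy matrix of the third-order operator $P_w(\lambda,0)$. As usual, $D$ agrees locally, up to a nonvanishing analytic factor, with the determinant of any Lyapunov--Schmidt reduction of $P_w(\lambda,\nu)$. The next lemma is the analogue for \eqref{lag} of results of \cite{Se,NR}.

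\begin{lemma}\label{evans}
For some $\Gamma\ne0$, $D(\lambda,\nu)=\Gamma\det(\lambda-\nu A)+\OO((|\lambda|+|\nu|)^3)$.
\end{lemma}

\begin{proof}
In \eqref{ansatz}, perturb $(B,V)$ by $(\dot B,\dot V)e^{\lambda t+\nu y}$. At fixed $\xi$, the variation of $p$ is $(\dot B_2-\tau\dot B_1+\dot V)e^{\lambda t+\nu y}$. Since $\tau''(0)\ne0$, this identifies $\C^2\times\mathcal V$ with the domain of $P_w(\lambda,\nu)$. The variation of $W$ is $(\nu\dot B,\lambda\dot B,\dot V)e^{\lambda t+\nu y}$. Composed with the inverse of \eqref{iso}, the operator $P_w(\lambda,\nu)$ therefore becomes
$$
(\dot B,\dot V)\mapsto\big((\lambda-\nu A)\dot B,\ \dot V-\nu\,\partial_wV_w\dot B\big)
+\OO\big(|(\lambda,\nu)|^2|\dot B|+|(\lambda,\nu)||\dot V|\big).
$$
Eliminating $\dot V$ leaves the matrix $\lambda-\nu A+\OO(|(\lambda,\nu)|^2)$.
\end{proof}

\subsection{Neutral modes and admissible paths}

We call a zero of $D$ \emph{transversal} if $\partial_\lambda D\ne0$ there, and if the local root $\lambda=\Lambda(\nu,w)$ satisfies $\Im\Lambda_\nu\ne0$. For $\nu=il$, the latter means that $\partial_l\Re\Lambda\ne0$. A \emph{neutral mode} is a nonzero $\zeta=(l,\omega)\in\R/\Z\times\R$ such that $D(i\omega,il)=0$. Our last assumption puts no restriction on the spectrum off the imaginary axis.
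\begin{itemize}
\item[(H3)] The neutral modes form $J\ge0$ pairs $\pm(l_j,\omega_j)$. They are transversal, and $0<\omega_1<\dots<\omega_J$.
\end{itemize}

At a transversal zero, let $a$ be the eigenvalue of $A$ with $\Im a\,\Im\Lambda_\nu<0$, and let $\Pi$ be its spectral projector. We define the \emph{drift} of this zero in the direction $\dot w\in\R^2$ by
\begin{equation}\label{drift}
\DD(\dot w)=\Re\Big[\Lambda_w\Big(\dot w-\frac{2i\Im\Lambda_\nu}{\Lambda_\nu-a}\,\Pi\dot w\Big)\Big].
\end{equation}
The first term is the variation of the growth rate. The second will come from an average over space. An analytic path $w^\flat:[0,1]\to\mathcal W$ is called \emph{admissible} if (H3) holds along it and every neutral mode has negative drift in the direction of the path.

We shall use the following remark. For $\gamma$ small, the real solutions of $D(\gamma+i\omega,il)=0$ have bounded frequency $\omega$, uniformly over compact families of profiles, constant ones included. To see this, apply Lemma~\ref{damp}(i) with $\varphi=\gamma t$ to the Bloch wave multiplied by a wide cut-off.

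\subsection{Roll-waves of small amplitude}

Assume \eqref{range}. A branch of roll-waves bifurcates from the uniform flow of each depth $h$. We parametrize these waves by $(h,E)$, where $E$ is a multiple of the squared amplitude. The functions $w$, $b$ and $D$ are analytic in $(h,E)$ up to $E=0$.

Measuring $\xi$, $t$, $p$ in units $h^2$, $h^{1/2}$, $h$ brings the depth to $1$ and the viscosity to $\delta h^{-3/2}$. This preserves \eqref{range} when $h\le1$, so it is enough to check signs at $h=1$. Put $\mu=1-2f>0$. The appendix establishes the following facts at $(h,E)=(1,0)$, where $k^2=(F-2)/\delta$.
\begin{itemize}
\item[(a)] The matrix $\partial w/\partial(h,E)$ is invertible. For some $n>-5/4$, in the basis $(\partial_h,\partial_E)$,
\begin{equation}\label{Ahopf}
A=\frac{k}{n+5/4}\begin{pmatrix}3f/2-n\mu/2&-3f/4\\ 3f/2+5\mu/8&-3f/4\end{pmatrix},
\end{equation}
and the eigenvalues of this matrix are not real.
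\item[(b)] The nontrivial Floquet exponent of the cycle $H$ is $-\frac{3f}{2\delta k}E+\OO(E^2)$.
\end{itemize}

\begin{proposition}\label{small}
Assume \eqref{range} and let $0<h_1<1$. For $E>0$ small enough, the path $\sigma\mapsto(h,E)$ with $h=1-\sigma(1-h_1)$ is admissible.
\end{proposition}

\begin{proof}
Facts (a) and (b) give (H1) and (H2). Since $M$ is proportional to $h^{5/4}$ at $E=0$, $w$ is a global parameter near the path. All estimates below are uniform in $h\in[h_1,1]$.

\emph{The uniform flow.} At $E=0$, the function $e^{i\kappa\xi+\lambda t}$ solves $Pr=0$ if
$$
\lambda^2+(2+\delta\kappa^2)\lambda+f^2\kappa^2+i\kappa=0 .
$$
For real $\kappa$, the only imaginary roots are $\lambda=-if\kappa$ with $\kappa\in\{0,\pm k\}$. In the variables $(y,t)$, all three correspond to $\zeta=0$. They lie on branches
$$
\Lambda_0=v_0\nu-d_0\nu^2+\OO(\nu^3),\qquad\Lambda_\pm=v_\pm\nu+\OO(\nu^2),
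$$
$$
v_0=-\frac{k\mu}2,\qquad d_0=\frac{k^2}2\Big(\frac14-f^2\Big)>0,\qquad v_\pm=\frac{2\mu k}{F\mp2ifk}\notin\R .
$$
Frequencies being bounded, all neutral modes are close to $\zeta=0$ when $E$ is small.

\emph{The neutral modes.} By the Weierstrass preparation theorem and Lemma~\ref{evans}, near the origin $D$ is a nonvanishing multiple of
$$
(\lambda-\Lambda_0)\mathcal Q+E\,\mathcal S,\qquad\mathcal Q=(\lambda-\Lambda_+)(\lambda-\Lambda_-),
$$
where $\mathcal S=d_1\det(\lambda-\nu A)+\OO(|(\lambda,\nu)|^3)$ is analytic and $d_1$ is real. For $\lambda=0$, the nonzero root is $\nu=Ed_1\det A/(v_0|v_+|^2)+\OO(E^2)$. It is the Floquet exponent in (b), so $d_1>0$ at $E=0$.

At $(\lambda,\nu)=(i\omega,il)$ we have
$$
\frac{\mathcal S}{\mathcal Q}=d_1\frac{|\omega-al|^2}{|\omega-v_+l|^2}+\OO(|\zeta|).
$$
This is bounded, and its real part has a positive lower bound. A neutral mode solves $i\omega-\Lambda_0(il)+E\mathcal S/\mathcal Q=0$. The real and imaginary parts of this equation give $l^2\asymp E$ and $\omega=v_0l+\OO(E)$.

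In this region we apply the implicit function theorem to the unknown $\lambda/\nu$, with the small parameters $\nu$ and $E/\nu$. It gives one simple root,
$$
\Lambda=v_0\nu-d_0\nu^2-d_2E+\nu\,\OO(|\nu|^2+|E/\nu|^2),\qquad d_2=d_1\frac{|v_0-a|^2}{|v_0-v_+|^2}>0,
$$
where the $\OO$ term is analytic in $(\nu,E/\nu,h)$. Hence
\begin{equation}\label{derivs}
\Lambda_\nu=v_0-2id_0l+\OO(E),\quad\Lambda_E=-d_2+\OO(\sqrt E),\quad\Lambda_h=il\,\partial_hv_0+\OO(E).
\end{equation}
So $\Re\Lambda(il)$ vanishes exactly once for $l>0$. The zero is transversal and $\omega\ne0$. This is (H3) with $J=1$.

\emph{The drift.} Take $\dot w=-\partial_h$. Since $\Pi=(A-\bar a)/(2i\Im a)$, the $E$-component of $\Pi\dot w$ is $-A_{21}/(2i\Im a)$. Then \eqref{drift} and \eqref{derivs} give
$$
\DD(-\partial_h)=d_2A_{21}\Big|\frac{\Im\Lambda_\nu}{\Im a}\Big|\,\frac{v_0-\Re a}{|v_0-a|^2}+\OO(E).
$$
Here $|\Im\Lambda_\nu|\asymp\sqrt E$. By \eqref{Ahopf}, at $E=0$ we have $A_{21}>0$ and
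$$
v_0-\Re a=-\frac{k\mu}4-\frac{k\,(5\mu/8+3f/4)}{2(n+5/4)}<0 .
$$
The drift is therefore negative for small $E$.
\end{proof}

\section{Nonlinear validation of the elliptic Whitham system}\label{s:valid}

\subsection{Main statement}

For $\eps>0$ small and $R$ large, set
$$
\Omega=\{z=(y,t)\ |\ t<-R\},\qquad\rho=|z|,\qquad\sigma=(R/\rho)^\eps\in(0,1).
$$

\begin{theorem}\label{main}
Let $w^\flat$ be an admissible path and $m\ge3$. There is $C$ such that the following holds for all small $\eps>0$ and all $R\ge R_0(\eps)$. The Whitham system \eqref{whitham} has a solution $w_0$ on $\overline\Omega$, which depends on $R$ only through $z/R$, with
$$
|w_0(z)-w^\flat(\sigma)|\le C\eps\sigma .
$$
The Saint-Venant system \eqref{lag} has a classical solution on $\R\times(-\infty,-R]$ such that, for some change of variable $\xi=B_1(y,t)$,
$$
\big|\nabla B_1-(M,\bq)(w_0)\big|+\sum_{j\le m}\Big|\partial_y^j\big[(h,u)(B_1(z),t)-(H,U)(y;w_0(z))\big]\Big|\le\frac C\rho .
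$$
The higher derivatives of $B_1$ are $\OO(1/\rho)$.
\end{theorem}

Thus $1/R$ is the usual modulation parameter. As $t\to-\infty$, the solution converges uniformly, up to a change of phase, to the wave $w^\flat(0)$. At $t=-R$ it is $\OO(\eps)$-close to the wave $w^\flat(1)$ on $|y|\le R$.

In the proof, implicit constants are independent of $\eps$ and $R$ unless stated otherwise. We set
$$
\hbar=\frac{\eps\sigma}\rho,\qquad
\Omega_\kappa=\{z+z'\ |\ z\in\Omega,\ z'\in\C^2,\ |z'|<\kappa|z|\}.
$$
Note that $\hbar\rho^2\ge\eps R$, which we take large. The number $\kappa>0$ will be decreased finitely many times. The set $\Omega_\kappa$ is invariant under backward translations in time. The functions $\rho$ and $\sigma$ extend holomorphically to it, and in estimates they stand for their moduli.

\subsection{Approximate solutions}

\begin{proposition}\label{approx}
There are $\kappa,c_0>0$ with the following property, for $\eps$ small and $R$ large. System \eqref{whitham} has a solution $w_0=w^\flat(\sigma)+\OO(\eps\sigma)$, holomorphic on $\Omega_\kappa$, such that on $\Omega$
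\begin{equation}\label{grad}
\partial_yw_0=-\eps\sigma\,(y+tA)^{-1}\dot w^\flat(\sigma)+\OO(\eps\hbar),\qquad A=A(w^\flat(\sigma)).
\end{equation}
There is a real modulated wave $p^a$ of the form \eqref{ansatz}, holomorphic on $\Omega_\kappa$, with
$$
W=(w_0,g(w_0),V_{w_0})+\OO(1/\rho)\ \text{ on }\Omega_\kappa,\qquad
|\nabla^j\NN(p^a)|\le C_je^{-c_0\rho}\ \text{ on }\Omega .
$$
\end{proposition}

\begin{proof}
Write $z=e^s(\sin\alpha,-\cos\alpha)$. By ellipticity, $\sin\alpha-A(w)\cos\alpha$ is invertible for $w$ near the path and $\alpha$ in a thin, convex, symmetric complex neighbourhood $O$ of $[-2,2]$. The first equation of \eqref{red} thus becomes an evolution equation in the angle,
\begin{equation}\label{polar}
\partial_\alpha w=\mathcal B(\alpha,w)\,\partial_sw+\mathcal C(\alpha,w)(\partial_s\UU_1,\partial_\alpha\UU_1),
\end{equation}
with $\mathcal B$ and $\mathcal C$ bounded and holomorphic.

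\emph{Leading order.} Since $\partial_s=-\eps\sigma\partial_\sigma$, we solve
$$
\partial_\alpha w_0=-\eps\,\mathcal B(\alpha,w_0)\,\sigma\partial_\sigma w_0,\qquad w_0|_{\alpha=0}=w^\flat(\sigma).
$$
By the Cauchy--Kovalevskaya theorem \cite{Ni}, the solution is holomorphic for $\sigma$ in a fixed neighbourhood of $[0,1]$, with a lifespan of order $1/\eps$ along segments of $O$. So it exists on all of $O$ for $\eps$ small. The difference $w_0-w^\flat(\sigma)$ is $\OO(\eps)$ and vanishes at $\sigma=0$, hence is $\OO(\eps\sigma)$. The identity $\partial_sw_0=(y+tA(w_0))\partial_yw_0$ then gives \eqref{grad}.

\emph{Formal series.} In the second equation of \eqref{red}, replace $\nabla$ by $\vartheta\nabla$, with $\vartheta$ a formal parameter. We seek $w=w_0+\widetilde w$ and $\UU$, where $\widetilde w$ and $\UU$ are series in $\vartheta$ without constant term and $\widetilde w|_{\alpha=0}=0$. At each order, $\UU_n$ is given by lower orders and $w_n$ solves a linear Cauchy--Kovalevskaya problem. The series is therefore unique and real, and it suffices to construct it near each $s_0\ge\log R$.

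We use Nagumo norms, as in \cite{CRSS}. Let $|\cdot|_O$ be the gauge of $O$, so that $|\alpha|\le3|\alpha|_O$, and let $S$ be large. On the set where $\mathfrak d=1-|s-s_0|/S-|\alpha|_O$ is positive, define $|v|_n=\sup\mathfrak d^n|v|$. Cauchy's inequality and integration along segments give
$$
|\partial_sv|_{n+1}\le\frac{3(n+1)}S|v|_n,\quad
|\partial_\alpha v|_{n+1}\le C(n+1)|v|_n,\quad
\Big|\int_0^\alpha v\Big|_n\le\frac3n|v|_{n+1}.
$$
For $\eta>0$, the norm $[v]=\sum_n(\eta e^{s_0})^n|v_n|_n/n!$ on formal series is submultiplicative. In this norm $\vartheta\nabla$ is a bounded operator, of norm at most $C_S\eta$. If $v$ has no constant term, then
$$
\Big[\int_0^\alpha v'\,\partial_sv\Big]\le\frac{18}S[v'][v],\qquad
\Big[\int_0^\alpha v'\,\partial_\alpha v\Big]+\Big[\int_0^\alpha v'v\Big]\le C[v'][v].
$$
We have to solve the second equation of \eqref{red} together with
$$
\widetilde w=\int_0^\alpha\Big(\mathcal B(w)\partial_s\widetilde w+(\mathcal B(w)-\mathcal B(w_0))\partial_sw_0+\mathcal C(w)(\partial_s\UU_1,\partial_\alpha\UU_1)\Big).
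$$
On a ball of small radius $r_0$, the right-hand side has Lipschitz constant $C(1/S+\eps+r_0)$ in $\widetilde w$ and $C$ in $\UU$. The map $\mathcal G$ has size and Lipschitz constant at most $C_S\eta$. Fix $S$ large and $r_0$ small, then $\eta$ small, and take $\eps S$ small. We obtain a contraction for a norm $[\widetilde w]+C'[\UU]$. The coefficients of $W=\sum\vartheta^nW_n$ therefore satisfy
\begin{equation}\label{gevrey}
|W_n|\le n!\,(C/\rho)^n\quad\text{on }\Omega_\kappa,\qquad n\ge1 .
\end{equation}

\emph{Summation.} The forms $w_n\,dy+b_n\,dt$ are closed. Let $B^n$ be their primitives. For $n\ge2$ we integrate from $\rho=\infty$, so that $|B^n|\le\rho\,n!\,(C/\rho)^n$. For a small $c'>0$, define
$$
(B,V)=\sum_n\chi_n(\rho)\,(B^n,V_n),\qquad\chi_0=\chi_1=1,\quad\chi_n(\rho)=\frac1{n!}\int_0^{c'\rho}r^ne^{-r}dr .
$$
On $\Omega_\kappa$ we have $|\chi_n|\le|c'\rho|^{n+1}/(n+1)!$ and $|1-\chi_n|\le C2^ne^{-c'|\rho|/4}$ for $n\geq2$. So the series converges. On a unit complex ball around any point, its sum differs by $\OO(e^{-c''\rho})$, for some $c''>0$, from the plain partial sum of order $N=\lfloor c'|\rho|\rfloor$.

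By \eqref{gevrey}, $W^N=\sum_{n\le N}\vartheta^nW_n$ equals $W_0+\OO(1/\rho)$ for all complex $|\vartheta|\le2$. The residual $\NN^\sharp(W^N,\vartheta\nabla W^N,\dots)$ is thus bounded and holomorphic in this disc. It vanishes to order $N$ at $\vartheta=0$, so it is $\OO(2^{-N})$ at $\vartheta=1$. Cauchy's inequality gives the bounds on derivatives.
\end{proof}

Since $\partial_yB_1$ is bounded above and below, $(y,t)\mapsto(\xi,t)$ is a diffeomorphism of the half-plane. From now on $P$ is the linearization about $p^a$.

\subsection{One weight for each critical mode}

The remainder will decay roughly like $e^{\gamma t}$. The critical modes are then those with growth rate $\gamma$.

\begin{lemma}\label{modes}
There are arbitrarily small positive functions $\gamma(\sigma)=\gamma_0e^{C_0\sigma}$ with the following properties. At the wave $w^\flat(\sigma)$, the real solutions of $D(\gamma(\sigma)+i\omega,il)=0$ are $2J+2$ points $\pm\zeta_j(\sigma)$, $0\le j\le J$. They are transversal and analytic in $\sigma$, and $|\omega_0|<\omega_1<\dots<\omega_J$. Their drifts $\DD_j=\DD(\dot w^\flat)$ satisfy $\DD_j<\gamma'(\sigma)$.
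\end{lemma}

\begin{proof}
By compactness, for small $\gamma$ the solutions lie near the origin or near a neutral mode. Near a neutral mode there is exactly one, by transversality, and its drift is negative.

Near the origin, Lemma~\ref{evans} gives two branches $\Lambda=\nu(a+\OO(\nu))$ and $\Lambda=\nu(\bar a+\OO(\nu))$, analytic in $(\nu,w)$. Each carries exactly one solution. It is transversal and has $|l|\asymp\gamma$. There $\Lambda_w=\OO(\gamma)$, so $|\DD_0|\le C\gamma$. We take $C_0>C$, then $\gamma_0$ small.
\end{proof}

We fix such a function, with $\gamma\le c_0/2$ and small enough for Lemma~\ref{damp} to apply to the weights below. To the mode $\zeta_j$ we attach the Cauchy--Riemann operator $\TT=\partial_t-\Lambda_\nu\partial_y$. Its coefficient is frozen at the point under consideration, and so is $\Lambda_w$.

\begin{lemma}\label{weights}
For $0\le j\le J$ there is a real function $\varphi_j$, holomorphic on $\Omega_\kappa$, such that $\varphi_j-\gamma(\sigma)t$ is $\OO(\eps\sigma\rho)$ on $\Omega_\kappa$ and $\OO(\eps|t|)$ on $\Omega$. For some $c_1>0$ and all small $\eps$, it satisfies
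\begin{equation}\label{bracket}
\overline\TT\TT\varphi_j-\Re(\Lambda_w\overline\TT w_0)\ge c_1\hbar\quad\text{on }\Omega .
\end{equation}
\end{lemma}

\begin{proof}
First regard $\sigma$ as a parameter. By \eqref{grad}, $\Re(\Lambda_w\overline\TT w_0)=\eps\sigma\Phi+\OO(\eps\hbar)$, where
$$
\Phi=\Re\big[\Lambda_w(\overline{\Lambda_\nu}-A)(y+tA)^{-1}\dot w^\flat\big].
$$
In the coordinates $((y+t\Re\Lambda_\nu)/|\Im\Lambda_\nu|,\,t)=r(\cos\beta,-\sin\beta)$, the operator $\overline\TT\TT$ is the Laplacian. For $\Theta$ homogeneous of degree $-1$, set
$$
\langle\Theta\rangle=\frac1\pi\int_0^\pi\Theta|_{r=1}\sin\beta\,d\beta
=\frac1\pi\int_\R\Theta(y,-1)\frac{|\Im\Lambda_\nu|}{|y-\Lambda_\nu|^2}\,dy .
$$
The function $\psi=r\int_0^\beta\sin(\beta-\beta')\,\Theta|_{r=1}(\beta')\,d\beta'$ solves $\overline\TT\TT\psi=\Theta$. It vanishes on the whole line $t=0$ if $\langle\Theta\rangle=0$.

By Poisson's formula, the averages of $1/(y-a)$ and $1/(y-\bar a)$ are $1/(\Lambda_\nu-a)$ and $1/(\overline{\Lambda_\nu}-\bar a)$. Decomposing $\dot w^\flat$ along the eigenvectors of $A$, we find $\langle\Phi\rangle=\DD_j$. We also have $\langle1/r\rangle=2/\pi$. Finally $t\log(\rho/r)$ is homogeneous of degree one and vanishes on $t=0$, so an integration by parts gives
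$$
\langle\overline\TT\TT(t\log\rho)\rangle=\langle\overline\TT\TT(t\log r)\rangle=\langle2t/r^2\rangle=-1 .
$$
Hence there is $\psi_j(z;\sigma)$, homogeneous of degree one and vanishing on $t=0$, with
$$
\overline\TT\TT\psi_j=\Phi+\gamma'\,\overline\TT\TT(t\log\rho)+\frac\pi{2r}(\gamma'-\DD_j).
$$
It is analytic in $(\beta,\sigma)\in[0,\pi]\times[0,1]$. Now let $\sigma=\sigma(z)$ and $\varphi_j=\gamma(\sigma)t+\eps\sigma\psi_j(z;\sigma)$. Since $\nabla\sigma=-\eps\sigma\nabla\log\rho$,
$$
\nabla^2\varphi_j=\eps\sigma\big(\nabla^2\psi_j-\gamma'\nabla^2(t\log\rho)\big)+\OO(\eps\hbar),
$$
and \eqref{bracket} follows from $\DD_j<\gamma'$.
\end{proof}

\subsection{Separation of critical modes}

We now build an operator which acts as $e^{\varphi_j}$ on the $j$-th mode. For $1\le j\le J$, let
$$
\Gamma_j(\sigma,\lambda)=\frac{\alpha_j+\beta_j\lambda}{(1+\lambda)^{2J+3}}\prod_{0\le j'\le J,\ j'\ne j}(\lambda^2+\omega_{j'}^2),
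$$
where the real numbers $\alpha_j(\sigma),\beta_j(\sigma)$ are chosen so that $\Gamma_j(\sigma,\pm i\omega_j)=1$. This is the Laplace transform of a kernel $\check\Gamma_j(\sigma,t')$, equal to $e^{-t'}$ times a polynomial vanishing at $t'=0$. With $\mathbf e=(0,1)$, define
$$
Gv(z)=\int_0^\infty G(z,t')\,v(z-t'\mathbf e)\,dt',\qquad
G(z,t')=\sum_{j\ge1}(\varphi_j-\varphi_0)(z)\,\check\Gamma_j(\sigma,t'),
$$
$$
\Psi(z,\omega)=\varphi_0+\sum_{j\ge1}(\varphi_j-\varphi_0)\,\Gamma_j(\sigma,i\omega),\qquad
Q=e^{-G}P_{\varphi_0}e^{G}.
$$
By construction,
\begin{equation}\label{hess}
\nabla_z^2\Psi=\nabla^2\varphi_j+\OO(\eps\hbar)\quad\text{when }\omega=\pm\omega_j+\OO(\eps),\quad0\le j\le J .
\end{equation}

The exponentials are defined by their series. On $\Omega$ we have $|G(z,t')|\le C\eps|t|e^{-t'/2}$. So $G$ and $G^*$ map $L^2$ with weight $\rho^ne^{\beta|t|}$ to $L^2$ with weight $\rho^ne^{\beta'|t|}$, with norm at most $C\eps/(\beta-\beta')$, for $-1/4\le\beta'<\beta\le1/4$. For the $N$-th power we divide $[\beta',\beta]$ into $N$ equal steps. This yields
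\begin{equation}\label{loss}
\|\rho^ne^{(\beta-C\eps)|t|}e^{\pm G^*}v\|\le C\|\rho^ne^{\beta|t|}v\|,\qquad|\beta|\le1/8,\ |n|\le4,
\end{equation}
and the same bound in Sobolev norms.

To describe $Q$ we use operators $Kv(z)=\int_0^\infty K(z,y,t')v(z-t'\mathbf e)dt'$. The kernel $K(z,\theta,t')$ is holomorphic for $z\in\Omega_\kappa$ and $|\Im\theta|<\kappa$, periodic in $\theta$, and zero at $t'=0$. For $\kappa<1/4$ we set
$$
\|K\|_\kappa=\int_0^\infty e^{\kappa t'}\sup_{z,\theta}\frac{|K|+|\partial_{t'}K|}{|\sigma|}\,dt' .
$$
The \emph{symbol} of an operator built from such kernels and from two-scale differential operators is obtained by freezing $z$, conjugating by $e^{ily+i\omega t}$ and acting on periodic functions of $\theta$.

\begin{lemma}\label{conj}
For $\eps$ small, $Q=P_{\varphi_0}+\sum_{|\beta|\le3}K_\beta\partial^\beta$ with $\|K_\beta\|_\kappa=\OO(\eps)$. For bounded $\zeta$ with small imaginary part, and $z\in\Omega_\kappa$, the symbol of $Q$ is
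\begin{equation}\label{symbol}
Q(z,\zeta)=P_{w_0(z)}(i\omega+\Psi_t,\ il+\Psi_y)+\OO(\eps^2\sigma+1/\rho).
\end{equation}
The error is holomorphic in $(z,\zeta)$, as an operator from $H^3_{\rm per}$ to $L^2_{\rm per}$.
\end{lemma}

\begin{proof}
Omitting $\theta$, the kernel of $[G,K]$ is the integral over $t_1+t_2=t'$ of
$$
G(z,t_1)\big(K(z-t_1\mathbf e,t_2)-K(z,t_2)\big)+\big(G(z,t_1)-G(z-t_2\mathbf e,t_1)\big)K(z,t_2).
$$
We have $|G|\le C\eps\sigma\rho\,e^{-t_1/2}$ and $|\nabla_zG|\le C\eps\sigma e^{-t_1/2}$. Let $\kappa'<\kappa$. In the first term, Cauchy's inequality gains a factor $t_1/((\kappa-\kappa')\rho)$. In the second, the difference costs a factor $t_2\le e^{(\kappa-\kappa')t_2}/(\kappa-\kappa')$. The derivative in $t'$, taken at fixed $t_1$, is bounded in the same way. Thus
$$
\|[G,K]\|_{\kappa'}\le\frac{C\eps}{\kappa-\kappa'}\|K\|_\kappa,\qquad\text{hence}\qquad
\|\mathrm{ad}_G^N\,K\|_{\kappa/2}\le(C\eps N)^N\|K\|_\kappa .
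$$

Write $P_{\varphi_0}=\sum_{|\beta|\le3}a_\beta(z,y)\partial^\beta$. By Proposition~\ref{approx}, the $a_\beta$ are, up to $\OO(1/\rho)$, the coefficients of $P_{w_0}$ with derivatives shifted by $\nabla\varphi_0$. So $\nabla_za_\beta=\OO(\hbar)$ and $\|[G,a_\beta]\|_\kappa=\OO(\eps^2)$. For $\partial\in\{\partial_y,\partial_t\}$, the commutator $[\partial,G]$ has the kernel $\partial G$, of norm $\OO(\eps)$. Summing the commutator series, we get in the kernel norm
$$
e^{-G}a_\beta e^G=a_\beta+\OO(\eps^2),\qquad e^{-G}\partial e^G=\partial+(\partial G)+\OO(\eps^2).
$$
We multiply these expressions and move the derivatives to the right. The symbol of a product differs from the product of the symbols by terms containing a derivative or a shift in $z$, and these are $\OO(1/\rho)$. As $(\partial G)$ has the symbol $\partial(\Psi-\varphi_0)$, this gives \eqref{symbol}.
\end{proof}

\subsection{A Carleman estimate}

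\begin{proposition}\label{carleman}
For $\eps$ small and $R\ge R_0(\eps)$, every $v\in C_c^\infty(\Omega)$ satisfies
$$
\|\rho^{-2}\sqrt\hbar\,v\|\le C\|\rho^{-2}Q^*v\| .
$$
\end{proposition}

\begin{proof}
\emph{High frequencies.} In the variables $(y,t)$, the norm of $X^0$ controls all derivatives up to order two, and also $\partial_y^2(\partial_t-\bq M^{-1}\partial_y)v$. Since $\bq>0$, every third derivative of $v$ has the form $v_1+\partial_tv_2$, with $v_1,v_2$ combinations of these controlled derivatives. A factor $\partial_t$ can be absorbed in a kernel. So $Q^*-P_{\varphi_0}^*$ is a sum of controlled derivatives followed by integral operators of size $\OO(\eps)$. Lemma~\ref{damp}(i) then gives
\begin{equation}\label{apriori}
\|v\|_{X^0}\le C(\|Q^*v\|+\|v\|).
\end{equation}
(The Jacobian $M$ only adds a slowly varying term to the weight.) We may thus fix $N$ so that, when $\|Q^*v\|\le\|v\|$, at least half of $\|v\|^2$ is carried by the frequencies $|\omega|\le N$. We also take $N$ larger than all the $|\omega_j|$.

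By \eqref{symbol} and Lemma~\ref{modes}, for $\eps$ small and $|\omega|\le N$, the operator $Q(z,\zeta)$ is invertible except at $2J+2$ points $\zeta_*$, which are $\OO(\eps)$-close to the $\pm\zeta_j$. At such a point, $Q$ and its adjoint have one-dimensional kernels, spanned by unit vectors $\phi$ and $\phi^*$. Transversality gives $\|Q(z,\zeta)^{-1}\|\le C/|\zeta-\zeta_*|$ nearby. Therefore, near $\zeta_*$, every $X\in L^2_{\rm per}$ satisfies
\begin{equation}\label{fibre}
\|X-\langle X,\phi^*\rangle\phi^*\|+|\zeta-\zeta_*|\,\|X\|\le C\|Q(z,\zeta)^*X\|_{H^{-3}_{\rm per}} .
\end{equation}

\emph{A local estimate.} We claim that there is $c_2\in(0,1)$ with the following property. For every $S\ge1$, if $R$ is large, $z_0\in\Omega$ and $v$ is supported in $|z-z_0|\le S\hbar_0^{-1/2}$, where $\hbar_0=\hbar(z_0)$, then
\begin{equation}\label{local}
\|Q^*v\|\ge c_2\sqrt{\hbar_0}\,\|v\| .
\end{equation}
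Suppose that this fails along a sequence $R\to\infty$, with $\eps$ and $S$ fixed and $\|v\|=1$. On the support of $v$, Taylor's formula in the slow variable gives $Q=Q_0+(z-z_0)\cdot Q_1+\OO(S^2/\rho)$. The operators $Q_0$ and $Q_1=\OO(\hbar_0)$ are periodic, with symbols $Q(z_0,\zeta)$ and $\nabla_zQ(z_0,\zeta)$. Since $\hbar\rho^2\to\infty$, for all $r\in H^3(\R^2)$
\begin{equation}\label{weak}
|\langle v,(Q_0+(z-z_0)\cdot Q_1)r\rangle|\le c_2\sqrt{\hbar_0}\,\|r\|+o(\sqrt{\hbar_0})\|r\|_{H^3}.
\end{equation}

Let $\hat v(\zeta)\in L^2_{\rm per}$ be the unitary transform of $v$, Bloch in $y$ and Fourier in $t$, with origin $z_0$. By \eqref{weak},
$$
\int_{|\omega|\le N}\|Q(z_0,\zeta)^*\hat v(\zeta)\|^2_{H^{-3}_{\rm per}}\,d\zeta\le C_S\,\hbar_0 .
$$
By \eqref{fibre}, on $|\omega|\le N$ and up to $o(1)$ in $L^2$, the function $\hat v$ is concentrated near the points $\zeta_*$ and parallel to $\phi^*$. Near each $\zeta_*$ put
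$$
\hat a(\eta)=\sqrt{\hbar_0}\,\langle\hat v(\zeta_*+\sqrt{\hbar_0}\,\eta),\phi^*\rangle .
$$
Then $\eta\hat a$ is bounded in $L^2$ by \eqref{fibre}, and $\nabla\hat a$ is bounded by the support condition. Along a subsequence, these functions converge strongly in $L^2$. Their limits are the Fourier transforms of functions $a_*$ with $a_*,\nabla a_*,za_*\in L^2(\R^2)$ and $\sum\|a_*\|^2\ge1/2$.

In \eqref{weak}, take $\hat r=\hbar_0^{-1/2}\hat\chi((\zeta-\zeta_*)/\sqrt{\hbar_0})\,\phi$ with $\hat\chi\in C_c^\infty$, and divide by $\sqrt{\hbar_0}$. Since $Q(z_0,\zeta_*)\phi=0$, we obtain in the limit $|\langle a_*,\mathcal L\chi\rangle|\le c_2\|\chi\|$, where
$$
\mathcal L=\lim\Big(-i\langle\nabla_\zeta Q\,\phi,\phi^*\rangle\cdot\nabla+\hbar_0^{-1}\langle\nabla_zQ\,\phi,\phi^*\rangle\cdot z\Big).
$$
Thus $\|\mathcal L^*a_*\|\le c_2$.

We compute $\mathcal L$ from \eqref{symbol} and \eqref{hess}. By Cauchy's inequality, the error in \eqref{symbol} has $z$-derivative $\OO(\eps\hbar+\rho^{-2})$. The number $\mathfrak c=\langle\partial_\lambda P_w\phi,\phi^*\rangle$ is bounded away from zero, as the root $\Lambda$ is simple. The corresponding pairings for $\partial_\nu P_w$ and $\partial_wP_w$ are $-\mathfrak c\Lambda_\nu$ and $-\mathfrak c\Lambda_w$, up to $\OO(\eps)$. Hence, up to $\OO(\eps)$ in the coefficients,
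$$
\mathcal L=\mathfrak c\,\big(\TT+\hbar_0^{-1}\,z\cdot\nabla(\TT\varphi_j-\Lambda_ww_0)(z_0)\big).
$$
For the mode $-\zeta_j$ the coefficients are conjugated. The commutator $[\mathcal L,\mathcal L^*]$ is the constant
$$
2|\mathfrak c|^2\hbar_0^{-1}\big(\overline\TT\TT\varphi_j-\Re(\Lambda_w\overline\TT w_0)\big)+\OO(\eps).
$$
By \eqref{bracket} it is at least some $c_3>0$, independent of $S$. So $\|\mathcal L^*a_*\|^2\ge c_3\|a_*\|^2$, and $c_3/2\le(2J+2)c_2^2$. This is false for small $c_2$, which proves the claim.

\emph{Patching.} The function $\hbar$ is almost constant on balls of radius $S\hbar^{-1/2}\ll\rho$. Take a partition $\sum\chi_i^2=1$ subordinate to such balls, with bounded overlap and $\nabla^n\chi_i=\OO((\sqrt\hbar/S)^n)$. Apply \eqref{local} to $\chi_iv$, multiply by the local value of $\rho^{-2}$, and sum the squares. The commutator of $\chi_i$ with a derivative of order at most three is of order at most two. Its commutator with an integral operator contains the factor $\chi_i(z)-\chi_i(z-t'\mathbf e)$, and the powers of $t'$ that arise are absorbed by the decay of the kernel. Both gain $\sqrt\hbar/S$, so
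$$
c_2\|\rho^{-2}\sqrt\hbar\,v\|\le C\|\rho^{-2}Q^*v\|+\frac CS\|\rho^{-2}\sqrt\hbar\,v\|_{X^0}.
$$
We bound the last term by \eqref{apriori}. The commutator with the weight $\rho^{-2}\sqrt\hbar$ has relative size $\OO(1/R)$. Taking $S$ large, then $R$ large, ends the proof.
\end{proof}

\subsection{From residuals to remainders}

We now prove Theorem~\ref{main}. Let $v\in C_c^\infty(\Omega)$. The function $\widetilde v=e^{G^*}e^{\varphi_0}v$ is compactly supported in $y$, vanishes near $t=-R$, and decays exponentially in $H^3$ as $t\to-\infty$. So Proposition~\ref{carleman} applies to it, and $Q^*\widetilde v=e^{G^*}e^{\varphi_0}P^*v$. Using \eqref{loss} on both sides, and $\sqrt\hbar\ge1/\rho$, we find
$$
\|\rho^{-3}e^{\gamma t-C\eps|t|}v\|\le C\|\rho^{-2}e^{\gamma t+C\eps|t|}P^*v\| .
$$
Let $\ww=\rho^2e^{3\gamma(\sigma)|t|/4}$. For $\eps$ small compared with $\gamma_0$, this implies $\|\ww^{-2}v\|\le C\|\ww^{-1}P^*v\|$. By duality, $P$ has a real linear right inverse $\mathcal I$ with $\|\ww\,\mathcal I\psi\|\le C\|\ww^2\psi\|$. Lemma~\ref{damp}(ii), with $\varphi=-\log\ww$, improves this to
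\begin{equation}\label{inverse}
\|\ww\,\mathcal I\psi\|_{X^m}\le C\|\ww^2\psi\|_{L^2H^m}.
\end{equation}

Write $\NN(p^a+r)=\NN(p^a)+Pr+\NN_2(r)$. The function $\NN_2(r)$ is a polynomial in $r_\xi,r_t,r_{\xi\xi},r_{\xi t},r_{\xi\xi t}$, with coefficients smooth in $r_\xi$. Each of its terms is at least quadratic, and at most linear in $(r_{\xi t},r_{\xi\xi t})$. The norm of $X^m$ controls the first three arguments in $L^\infty H^m$ and the last two in $L^2H^m$. So, for small arguments,
$$
\|\ww^2(\NN_2(r)-\NN_2(r'))\|_{L^2H^m}\le C(\|\ww r\|_{X^m}+\|\ww r'\|_{X^m})\,\|\ww(r-r')\|_{X^m}.
$$
Since $\gamma\le c_0/2$, we have $\|\ww^2\NN(p^a)\|_{L^2H^m}\le Ce^{-c_0R/8}$. For $R$ large, the map $r\mapsto-\mathcal I(\NN(p^a)+\NN_2(r))$ is therefore a contraction on a ball $\|\ww r\|_{X^m}\le Ce^{-c_0R/8}$.

Its fixed point gives an exact solution $p^a+r$. The functions $r_\xi$ and $r_t$, and their space derivatives up to order $m$, are $\OO(\rho^{-2})$. With Proposition~\ref{approx}, this proves Theorem~\ref{main}. \qed

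\section{Non-saturation of the instability}\label{s:sat}

\begin{theorem}\label{drain}
Assume \eqref{range}. Let $0<\eta<h_1<1$, $\ell>0$ and $m\ge3$. There exist $T>0$ and a classical solution of \eqref{sv} on $\R\times[0,T]$, bounded in $W^{m,\infty}(\R)$ and with $h_1-\eta\le h\le1+\eta$, such that
$$
\|(h,u)(\cdot,0)-(1,1)\|_{W^{m,\infty}(\R)}\le\eta,\qquad
\sup_{|x|\le\ell}\big|(h,u)(x,T)-(h_1,\sqrt{h_1})\big|\le\eta .
$$
\end{theorem}

\begin{proof}
Apply Theorem~\ref{main} to the path of Proposition~\ref{small}. Its profiles are $\OO(\sqrt E)$-close, with their derivatives, to the uniform flows of depth $1-\sigma(1-h_1)$. Choose $E$ small, then $\eps$ small, then $R$ large. This gives the bounds on $h$.

At $t=-R$ we have $\sigma\ge2^{-\eps/2}$ for $|y|\le R$. This set corresponds to an $x$-interval of length at least $R/C$, which gives the final state. As $t\to-\infty$, both $\sigma$ and $1/\rho$ tend to zero uniformly in $y$. Since $\partial_x=h(\partial_yB_1)^{-1}\partial_y$, the solution is $\eta$-close to $(1,1)$ in $W^{m,\infty}$ at some early time. It remains to translate in $x$ and $t$.
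\end{proof}

These solutions are specially prepared, but they constrain most others. Fix $m\ge3$ and $0<\eta<1$. Let $\mathfrak B$ be the closed ball of radius $\eta$ around $(1,1)$ in $W^{m,\infty}(\R)$. We give it the topology of locally uniform convergence, for which it is compact and metrizable.

\begin{corollary}\label{generic}
Assume \eqref{range}. For every compact $\mathcal K\subset(0,\infty)\times\R$, there is a dense open set of data in $\mathfrak B$ for which \eqref{sv} has no global classical solution with values in $\mathcal K$. This set contains compactly supported perturbations and periodic ones. For a residual set of data in $\mathfrak B$, any global classical solution satisfies
$$
\sup_{x\in\R,\ t\ge0}\Big(h+\frac1h+|u|\Big)=\infty .
$$
\end{corollary}

\begin{proof}
Theorem~\ref{drain} gives a reference solution which starts in $\mathfrak B$ and whose depth at time $T$ is below $\frac12\min_{\mathcal K}h$ on an interval. Consider any classical solution on $[0,T]$ with values in $\mathcal K$. In mass coordinates, its difference $(\widetilde\tau,\widetilde u)$ with the reference solution is bounded and satisfies
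$$
\widetilde\tau_t=\widetilde u_\xi,\qquad
\widetilde u_t=\big(\delta\tau^{-2}\widetilde u_\xi+\OO(|\widetilde\tau|)\big)_\xi+\OO(|\widetilde\tau|+|\widetilde u|).
$$
The constants depend only on $\mathcal K$ and on the reference solution. An energy estimate, justified by truncating the weight, shows that $I(t)=\int e^{-|\xi|}(\widetilde\tau^2+\widetilde u^2)\,d\xi$ obeys $I(T)\le e^{CT}I(0)$. But $I(T)$ has a positive lower bound, and $I(0)$ is continuous on $\mathfrak B$. So there is an open neighbourhood of the reference datum in which no datum has a solution staying in $\mathcal K$.

The union of the translates of this neighbourhood is open. It is also dense. Indeed, any element of $\mathfrak B$ can be joined, far away, to a translate of the reference datum, by shrinking both perturbations slightly and using a slowly varying cut-off. The same cut-offs show that compactly supported perturbations are dense, hence so are periodic ones. The last assertion follows from Baire's theorem.
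\end{proof}

\section{Conclusion}

An elliptic Whitham system is ill-posed as an initial-value problem. Yet it governs exact solutions over infinite times and over arbitrarily long paths of waves. For shallow flows, this rules out any saturation bound that is uniform in time and in the size of the domain. In particular, no weakly nonlinear model can describe all small data for all times, however small $F-2$ may be.

The result has several limitations. The scales involved span a ratio exponentially large in $1/\eps$, so nothing is claimed about channels of moderate length. The depth becomes arbitrarily small, but we do not prove that it vanishes in finite time. For generic data we do not know which of $h$, $1/h$ and $u$ is unbounded. Finally, admissibility is only shown to be sufficient. Reversing the path of Proposition~\ref{small} changes the sign of the drift, so our construction produces shallow layers and not deep ones. Whether paths of larger roll-waves lead to arbitrarily large depths is a spectral question, to which Theorem~\ref{main} would apply.

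\appendix
\section{The Whitham system at the Hopf bifurcation}

We prove facts (a) and (b) of Section~\ref{s:spec}. Impose $c=\sqrt h+\bq/h$, so that $H=h$ solves \eqref{prof}. A transversal Hopf bifurcation occurs at $\bq=fh^{3/2}$, $\delta\bq k^2=\mu/h$. The bifurcating branch is analytic in $(h,\alpha)$, where $\alpha\in\R$ is the first Fourier coefficient of a suitable translate of $H/h$. Changing the sign of $\alpha$ is a shift by half a period. So $w$, $b$ and $D$ are analytic in $(h,\alpha^2)$.

Take $h=1$ and $H=1+v$. Up to terms of order $\alpha^4$, \eqref{prof} reads
$$
\delta\bq k^2v''+(1-2\bq)v+s_2v^2+s_3v^3=k\Big((f^2-\bq^2)v+\tfrac32f^2v^2-f^2v^3\Big)',
$$
with $s_2=-1+4f-f^2$ and $s_3=1-6f+3f^2$. We insert
$$
v=2\alpha\cos y+\alpha^2\big(H_0+2\Re(H_2e^{2iy})\big)+\dots,\qquad\bq=f+q_2\alpha^2+\dots,
$$
and replace $k$ by $k(1-N\alpha^2+\dots)$, where now $k^2=(F-2)/\delta$. The harmonics $0$ and $2$ give
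$$
H_0=-\frac{2s_2}\mu,\qquad H_2=\frac{s_2-3ikf^2}{3\mu}.
$$
The first harmonic gives, at order $\alpha^3$,
$$
\mu\Big(2N-\frac{q_2}f\Big)-2q_2+2ikfq_2+(2s_2-3ikf^2)(H_0+H_2)+3(s_3+ikf^2)=0 .
$$
The mean of $1/H$ is $1+\tau_2\alpha^2+\dots$, with $\tau_2=2-H_0=2f(2-f)/\mu$. The imaginary and real parts of the last equation yield
$$
q_2=-\frac{3f}4\tau_2,\qquad
\mu^2N=\frac53s_2^2+\frac32k^2f^4-\frac32\mu s_3+\mu q_2+\frac{\mu^2q_2}{2f}.
$$
We set $E=\tau_2\alpha^2$ and $n=N/\tau_2$.

By Liouville's formula, the nontrivial Floquet exponent is the mean of $(f^2H-\bq^2/H^2)/(\delta\bq k)$. To leading order, the mean of the numerator is $(-2fq_2-3f^2\tau_2)\alpha^2=-\frac32f^2E$. This proves (b).

In the basis $(\partial_h,\partial_E)$,
$$
k\begin{pmatrix}dM\\ dL-dM\end{pmatrix}=\begin{pmatrix}5/4&n\\-1&1\end{pmatrix},\qquad
\begin{pmatrix}d\bq\\ dc-d\bq\end{pmatrix}=\begin{pmatrix}3f/2&-3f/4\\ \mu/2&0\end{pmatrix}.
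$$
This gives \eqref{Ahopf} provided $n\ne-5/4$. Up to a positive factor, the discriminant of that matrix is
$$
\Big(\frac{3f}4-\frac{n\mu}2\Big)^2-\frac{3f\mu}2\Big(n+\frac54\Big)=\frac{9f^2}{16}\Big((Y-3)^2-8-\frac{10}3X\Big),
$$
where $Y=2\mu n/(3f)$ and $X=F-2$. It remains to show that this quantity is negative, which also forces $n>-5/4$. The formula for $N$ gives
$$
Y=Y_0+\frac{k^2}{2F(2F-1)},\qquad
36\,Y_0=\frac{2F^4-34F^3+99F^2-52F+20}{F(2F-1)} .
$$
By \eqref{range}, $0<Y-Y_0\le4$ and $0<X\le18$. Division gives
$$
36\,Y_0=X^2-12.5\,X+12.25-\frac{10.75\,F-20}{F(2F-1)},
$$
and the last fraction lies in $(0,1)$ for $F\ge2$. Since $X^2-1.7X+4.05>0$, we get $Y>0.2-0.3X$. We also have $Y\le4+(5.5X+12.25)/36<5.8+0.3X$. Hence
$$
|Y-3|<2.8+0.3X<\sqrt{8+10X/3}.
$$
The last inequality holds at $X=0$ and at $X=18$, and in between by concavity. This proves (a).

\end{document}
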